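# Localized Cooper pairs at finite density and arbitrarily weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that attraction localizes the ground state of the Anderson–Hubbard model at finite particle density, in any dimension and uniformly in the system size. No Fermi sea is frozen. For hopping $V$, disorder $W$ and interaction $U<0$, it suffices that $W(W+|U|)$ exceed $V^2$ by a logarithmic factor. Pair correlations then decay as a stretched exponential and the superfluid stiffness vanishes. In three dimensions the insulator therefore reaches every disorder strength of the noninteracting metal, and the critical disorder is at most $V^2/|U|$ up to logarithms.

PACS numbers: 74.20.-z, 72.15.Rn, 71.10.Fd

Transport and tunneling experiments on disordered superconductors indicate that Cooper pairs can outlive superconductivity and form an insulator [1]. Lages and Shepelyansky [2] found numerically that the attraction can itself cause this localization. They placed two particles above a frozen Fermi sea in the three-dimensional Anderson model, on lattices of side $L\le16$. The pair stayed localized down to $W_s\approx0.35\,W_c$, where $W_c\approx16.5V$ is the one-particle transition. They attributed the shift to the doubled mass of the pair, and conjectured a corresponding transition in the many-body system. Here we prove the existence of the localized phase in the full many-body problem, and show that its border tends to zero at strong attraction.

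The model is defined on the torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $L\ge3$, by

$$H=-V\sum_{\langle xy\rangle,\sigma}(c^\dagger_{x\sigma}c_{y\sigma}+{\rm h.c.})+\sum_x\Big[\varepsilon_x(n_x-1)-u\,(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12)\Big].\tag{1}$$

Here $u=|U|$ and $\varepsilon_x=E_x-\mu$, with $E_x$ independent and uniform in $[-W/2,W/2]$ and $|\mu|\le W/2$. Ground states are taken in the whole Fock space, and $\mu=0$ corresponds to half filling. Distances are in the maximum norm, $B(x,r)$ is a ball, and $X^r$ is the $r$-neighborhood of a set $X$. An operator is even if it commutes with the fermion parity.

The closest earlier study of (1) is the quantum Monte Carlo work [3]. For $L\le6$, quarter filling and $U=-4V$ it indicates an insulator above $W\approx6V$. At large $u$ the model reduces perturbatively to hard-core bosons with hopping of order $V^2/u$, for which nonrigorous theories predict an insulator in a strong random potential [4]. Proofs of localization with interactions cover a fixed number of particles [5], chains [6,7], and ground states of Ising and rotator models that map to classical ferromagnets [8]. Perturbations of gapped product states are also understood [9], but (1) has no uniform gap, since $\varepsilon_x$ can be arbitrarily small. We know of no earlier proof for (1), or for its hard-core boson limit, at finite density in $d\ge2$.

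Our result involves the logarithmic factor
$$\ell=2+\log\frac{\max(V,W,u)}{\min(V,W,u)} .$$

**Theorem.** *There are constants $A,\beta>0$, depending only on $d$, with the following property. Suppose that*
$$W(W+u)\ge \ell^AV^2 .\tag{2}$$
*Let $x\in\Lambda$ and $r\ge r_0:=\ell^A$. Outside an event of probability at most*
$$\pi(r)=r^{-d(\log r/\log r_0)^\beta},$$
*there is a state $\omega$ of definite particle number such that*
$$|\langle OO'\rangle-\omega(O)\langle O'\rangle|\le e^{-r^\beta}\|O\|\,\|O'\| .\tag{3}$$
*Here $O$ and $O'$ are any even operators supported in $B(x,r/2)$ and outside $B(x,r)$, respectively. The bracket refers to any ground state of $H+J$, where $J$ is any even Hermitian operator supported outside $B(x,r)$.*

The pair operator $\Delta_x=c_{x\downarrow}c_{x\uparrow}$ has $\omega(\Delta_x)=0$. So for $|x-y|>r\ge r_0$,
$$|\langle\Delta_x\Delta^\dagger_y\rangle|\le e^{-r^\beta}\quad\text{with probability at least }1-\pi(r).\tag{4}$$
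Since $\pi(r)$ decays faster than any power, the averaged pair structure factor is bounded uniformly in $L$. As $J$ may contain pairing fields, even a surrounding superconductor induces at most $e^{-r^\beta}$ of order parameter at $x$.

To prove the theorem we first move every small $\varepsilon_x$ away from zero. We then bring the ground state close to a product state by local rotations of growing range, and restore the true energies cluster by cluster. The rotations adapt methods for gapped systems [9,10], and resonant blocks are rotated exactly, as in [7]. The counting of clusters follows multiscale analysis [11]. Two further tools deal with the closing gaps: a cutting inequality, and a local quantitative form of Lieb's uniqueness argument [12].

We begin with the constants. The symbol $C_d$ denotes constants depending only on $d$. For a large integer $b$ put
$$\beta=\frac{\log(3/2)}{\log b},\qquad \alpha=\Big\lceil \frac{9(d+2)}{\beta}\Big\rceil,\qquad \nu=5\alpha,$$
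$$R_k=b^k,\qquad \lambda_k=e^{-a(3/2)^k}=e^{-aR_k^\beta}.$$
We fix $b$ so that $b\ge C_d\nu$, which is possible because $\nu=O(\log b)$. Then we take $a$ large, and finally $A$ large.

Let $p=\ell^{-A/4}$ and $\Gamma=e^\ell/p$, and choose energy units with $pW=1$. Then $V,u\in[\Gamma^{-1},\Gamma]$, and (2) gives
$$\kappa:=4V(1+u/2)^{-1/2}\le4p .$$
Let $k_0$ be the least integer with $(3/2)^{k_0}\ge\log\Gamma$. At step $k$ the sign $\lesssim$ hides a factor $C_d(bR_k)^{C_d}$. After Lemma 1 we always have $k\ge k_0$, and there it may also hide $\Gamma^{C_d}$. For large $a$ all such factors are below $\lambda_k^{-1/4}$.

Let $S_0=\{x:|\varepsilon_x|<1\}$. A site belongs to $S_0$ with probability at most $2p$. For $S\subset S_0$, let $H(S)$ be (1) with $\varepsilon_x$ replaced by $1$ on $S$. Restoring a subset $K\subset S$ adds the operator
$$w_K=\sum_{x\in K}(\varepsilon_x-1)(n_x-1),\qquad\|w_K\|\le2|K| .$$

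A *sector* is a joint eigenspace of $N_\uparrow$ and $N_\downarrow$, and an operator is *neutral* if it preserves sectors. We write $\hat G=G-\min G$, where $\min G$ is the lowest eigenvalue. The *gap* is the difference of the two lowest eigenvalues, counted with multiplicity. A unitary has *range* $\rho$ if conjugation by it, or by its inverse, enlarges supports by at most $\rho$.

Excitations are counted from a basis state $\Omega$ of the occupation numbers. Let $P_X$ project on the occupations of $\Omega$ in $X$. A vector *lives in* $X$ if $P_{\Lambda\setminus X}$ fixes it. We use diagonal on-site operators $q_x$ with $1-P_x\le q_x\le\Gamma(1-P_x)$, and set $Q_X=\sum_{x\in X}q_x$ and $Q=Q_\Lambda$. For even $O$, let $\mathcal E_DO$ be the operator supported outside $D$ such that $P_DOP_D=P_D\,\mathcal E_DO$. The map $\mathcal E_D$ is positive and unital, so $\mathcal E_DG\ge\min G$.

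The hopping is small only in the form sense, so we use the norms
$$\|f\|_\pm=\|(1+Q)^{\pm1/2}f\|,\qquad \|O\|_*=\|(1+Q)^{-1/2}O(1+Q)^{-1/2}\| .$$
Let $O$ be neutral, Hermitian and supported in $X$. Applying $\mathcal E_{\Lambda\setminus X}$ gives $\pm O\le\|O\|_*(1+Q_X)$. In particular $\|O\|\le(1+\Gamma|X|)\|O\|_*$. The part $O^\circ=(1-P_X)O(1-P_X)$ annihilates $\Omega$ and satisfies
$$\pm O^\circ\le2\|O\|_*Q_X,\qquad \|O-O^\circ\|_*\le3\|O\Omega\|_- .\tag{5}$$
The second bound follows from $O-O^\circ=OP_X+P_XO-P_XOP_X$.

We can now state the property that controls locality at all scales. A Hermitian $F$ with $F\Omega=0$ has the *cutting property* $(\gamma,\eta,\rho)$ if for each $D\subset\Lambda$ there is a random set $\tilde D$, with $D\subset\tilde D\subset D^\rho$, such that
$$F-\overline{\mathcal E_{\tilde D}F}\ \ge\ \gamma Q_D-\eta Q_{D^\rho}.\tag{6}$$
The bar averages over $\tilde D$ at fixed disorder. Three rules follow.

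(i) Taking $D=\Lambda$ gives $F\ge(\gamma-\eta)Q$.

(ii) If $t=\eta/\gamma<1$, then $F$ also has the property $((1-t)\gamma,\ t^m\gamma,\ m\rho)$. Indeed, average (6) over the sets $D^{i\rho}$, $0\le i<m$, with weights proportional to $t^i$. The sum telescopes.

(iii) Let $Z_x$ be neutral, Hermitian and supported in $B(x,s)$, with $Z_x\Omega=0$ and $\|Z_x\|_*\le\delta$. Then $F+\sum Z_x$ has the property $(\gamma,\ \eta+4\delta(2s+1)^d,\ \rho+2s)$. Indeed, $Z_x-\mathcal E_{\tilde D}Z_x$ vanishes unless $B(x,s)$ meets $\tilde D$, and by (5) it is at least $-4\delta Q_{B(x,s)}$.

The induction concerns representations
$$\mathcal U^\dagger H(S)\,\mathcal U={\rm const}+F+v,\qquad F=\sum_xF_x,\quad v=\sum_xv_x,\quad F_x\Omega=0 .$$
Here $\mathcal U$ is a neutral unitary of range $\rho$, and $F_x,v_x$ are neutral, Hermitian and supported in $B(x,\rho)$. With $\lambda=\lambda_k$, we distinguish two sets of bounds.

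| | $\rho$ | $\Vert F_x\Vert_*\le$ | $\Vert v_x\Vert_*\le$ | cutting property of $F$ |
|---|---|---|---|---|
| normal form of order $k$ | $R_k$ | $\lambda^{-1}$ | $\lambda^{40}$ | $(\lambda,\lambda^{80},\rho)$ |
| rough form of order $k$ | $40\nu R_k$ | $\lambda^{-5/4}$ | $\lambda^{37}$ | $(\lambda^{5/4},\lambda^{80},\rho)$ |

A normal form is in particular a rough form.

To start, let $\Omega$ be the ground state of $H(S_0)$ at $V=0$, and let $q_x$ be the on-site excitation energy. Its nonzero values are $2|\varepsilon_x|$ and $u/2+|\varepsilon_x|$, with the modified $\varepsilon_x$. The hopping $t_e$ on a bond has norm at most $2V$. Each of its matrix elements involves a singly occupied site in the initial or the final state, so $\|t_e\|_*\le\kappa$. Put $F=Q+\sum t_e^\circ$. As $Q$ has the property $(1,0,0)$, (5) and (iii) give a normal form of order $1$ for large $A$.

**Lemma 1.** *A rough form of order $k\ge1$ yields a normal form of order $k+1$, with the same $\Omega$ and $q_x$ and with unitary $\mathcal U\mathcal W$. Moreover, for any $O$ supported in a set $X$,*
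$$\pm(F_{\rm new}-F)\le\lambda_k^{32}Q,\qquad\|[O,\mathcal W]\|\le\lambda_k^{32}|X|\,\|O\|.\tag{7}$$

*Proof.* Write $\lambda=\lambda_k$. Subtract constants so that $f=v_x\Omega$ is orthogonal to $\Omega$. By (i), $F\ge\lambda^2(1+Q)$ on $\Omega^\perp$. Hence $\psi=F^{-1}f\in\Omega^\perp$ obeys $\|\psi\|_+\lesssim\lambda^{35}$.

We first localize $\psi$. It minimizes $\langle\psi,F\psi\rangle-2{\rm Re}\langle f,\psi\rangle$. If $\tilde D$ misses $B(x,\rho)$, then $P_{\tilde D}f=f$, and comparison with $P_{\tilde D}\psi$ gives
$$\langle\psi,F\psi\rangle\le\langle\psi,P_{\tilde D}FP_{\tilde D}\psi\rangle\le\langle\psi,(\mathcal E_{\tilde D}F)\psi\rangle .$$
So (6) for $D_0=\Lambda\setminus B(x,2\rho)$ yields $\langle\psi,Q_{D_0}\psi\rangle\le\lambda^{78}\|\psi\|_+^2\lesssim\lambda^{148}$.

Let $D=\Lambda\setminus B(x,4\rho)$, $\psi_x=P_D\psi$ and $\phi=\psi-\psi_x$. Since $\langle\phi,F\psi\rangle=\langle\phi,f\rangle=0$, we have $\langle\phi,F\phi\rangle=-\langle\phi,F\psi_x\rangle$. Only terms $F_y$ meeting both $D$ and its complement contribute on the right. They are supported in $D_0$, so (5) bounds their sum by $\lesssim\lambda^{-2}\langle\psi,Q_{D_0}\psi\rangle$. Thus $\|\phi\|_+\lesssim\lambda^{72}$.

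The vector $f-F\psi_x=F\phi$ lives in $B(x,6\rho)$. Applying $P_{\Lambda\setminus B(x,6\rho)}$ to it removes all terms of $F$ supported outside that ball. Therefore $\|f-F\psi_x\|_-\lesssim\lambda^{70}$.

Define $\Sigma_x=|\Omega\rangle\langle\psi_x|-|\psi_x\rangle\langle\Omega|$ as a neutral operator on $B(x,4\rho)$. Its operator norm with respect to $\|\cdot\|_+$ is at most $2\|\psi_x\|_+\lesssim\lambda^{35}$. Split $\Lambda$ into boxes with sides between $\rho$ and $2\rho$, or take one box if $L<\rho$. Attach to each box the gate $\exp\sum_{x\in{\rm box}}\Sigma_x$. Multiply these gates in $C_d$ layers, each consisting of gates with disjoint supports. The product $\mathcal W$ has range $C_d\rho$ and satisfies the second bound in (7).

Each local term is affected by at most $C_d$ gates. Expanding them gives
$$\mathcal W^\dagger(F+v)\mathcal W=F+\sum_x\big(v_x+[F,\Sigma_x]\big)+\sum_x r_x ,$$
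where $r_x$ is supported in $B(x,C_d\rho)$ and $\|r_x\|_*\lesssim\lambda^{68}$. The bracket is supported in $B(x,6\rho)$ and maps $\Omega$ to $f-F\psi_x$. Put $Z_x=(v_x+[F,\Sigma_x])^\circ$ and $F_{\rm new}=F+\sum Z_x$. Then $\|Z_x\|_*\lesssim\lambda^{33}$, which gives the first bound in (7). By (5), each remaining term has $*$-norm at most $\lambda^{60}=\lambda_{k+1}^{40}$.

By (iii), $F_{\rm new}$ has the property $(\lambda^{5/4},\lambda^{32},13\rho)$. Rule (ii) with $m=4$ turns this into $(\lambda^{3/2},\lambda^{120},52\rho)$, as required. All ranges are at most $C_d\rho\le R_{k+1}$. ∎

A normal form of order $k\ge k_0$ screens perturbations of any strength. Write $R=R_k$ and $\lambda=\lambda_k$, and combine (6) with $\hat G\ge G-\overline{\mathcal E_{\tilde D}G}$. For even Hermitian $J$ supported outside $D^R$ we get
$$G=F+v+J\quad\Longrightarrow\quad\hat G\ge\lambda Q_D-\lambda^{39}|D| .\tag{8}$$
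For $|K|\lesssim1$, the choice $D=\Lambda\setminus K^{2R}$ gives in the same way
$$G_K=F+\mathcal U^\dagger w_K\mathcal U\quad\Longrightarrow\quad\hat G_K\ge\tfrac12\lambda\, Q_{\Lambda\setminus K^{2R}}-\lambda^{79}.\tag{9}$$
This allows us to restore many clusters at once.

**Lemma 2.** *Let $H(S)$ have a normal form of order $k\ge k_0$. Consider subsets $K\subset S$ with diameters at most $21\nu R$ and mutual distances greater than $20R$. If each $G_K$ has gap at least $\lambda$, then $H(S\setminus\bigcup K)$ has a rough form of order $k$.*

*Proof.* The ground state $\psi$ of $G_K$ lies in one sector. By (9), that sector contains a unit vector $\chi$ living in $K^{2R}$ with $\|\chi-\psi\|\lesssim\lambda^{39}$. Choose a basis state $\Omega^K$ of the sector that equals $\Omega$ outside $K^{2R}$. Choose a neutral unitary $g_K$ supported in $K^{2R}$ with $g_K\Omega^K=\chi$.

Let $Y_K$ be the sum of $\mathcal U^\dagger w_K\mathcal U-\min G_K$ and of all $F_x$ whose balls meet $K^{2R}$. It is supported in $K^{4R}$. The other $F_x$ annihilate $\chi$, so
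$$\|Y_K\chi\|=\|P_{\Lambda\setminus K^{4R}}\,\hat G_K(\chi-\psi)\|\lesssim\lambda^{38}.$$

The new unitary is $\mathcal U\prod g_K$. The new reference state equals $\Omega^K$ on each $K^{2R}$, where we set $q'_x=1-P'_x$, and is unchanged elsewhere. Primes refer to it. Let $F'$ consist of the unused $F_x$ and the terms $(g_K^\dagger Y_Kg_K)^\circ$, each assigned to a site of $K$. The remainders $g_K^\dagger Y_Kg_K-(g_K^\dagger Y_Kg_K)^\circ$ have norm $\lesssim\lambda^{38}$ and join the conjugated $v_x$. The range and norm bounds of a rough form follow. It remains to check (6).

Let $F^K$ be the analogue of $F'$ when only $K$ is restored. It annihilates $\Omega^K$ and differs from $g_K^\dagger\hat G_Kg_K$ by at most $\lambda^{37}$ in norm. Hence
$$F^K\ge\tfrac12\lambda\,(1-|\Omega^K\rangle\langle\Omega^K|).\tag{10}$$

Given $D$, let unions and sums run over those $K$ within distance $5R$ of $D$. Define
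$$D_*=D\cup\bigcup K^{8R},\qquad D_s=D_*\setminus\bigcup K^{sR}\quad(s=5,6).$$
Let $\tilde D$ be the random set that (6) assigns to $F$ and $D_s$. It misses the $4R$-neighborhood of every restored set, so $F'-\mathcal E_{\tilde D}F'=F-\mathcal E_{\tilde D}F$. Let $D'$ be the union of $\tilde D$ and the holes $T_K=K^{sR}\setminus\tilde D$. A term of $F'$ that meets $T_K$ is supported in $T_K\cup\tilde D$. Comparing term by term, we obtain
$$F'-\mathcal E_{D'}F'=F-\mathcal E_{\tilde D}F+\sum_K\mathcal E_{\Lambda\setminus T_K}F^K .$$
Since $T_K\supset K^{(s-1)R}$, (6) and (10) give
$$F'-\overline{\mathcal E_{D'}F'}\ge\lambda Q'_{D_s}+\sum_K\frac{\lambda\,Q'_{K^{(s-1)R}}}{2\Gamma|K^{5R}|}-\lambda^{80}Q'_{D_*^R}.$$
Every site of $D_*$ appears in a positive term for at least one of the two values of $s$. Averaging over $s$ proves (6) with $\gamma\gtrsim\lambda$. Finally, $D\subset D'\subset D_*^R\subset D^{40\nu R}$. ∎

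We turn to the gaps required in Lemma 2. Following Lieb [12], write a vector of the sector $(n,n')$ as a matrix $M$, indexed by the up and down configurations. Then
$$HM=hM+Mh-u\sum_x{\sf n}_xM{\sf n}_x ,\tag{11}$$
where $h$ is real symmetric and ${\sf n}_x$ is the occupation number of one species. The same formula holds for $H(S)$ and for the restriction $H_B$ of (1) to a ball $B$.

Call $B$ *$\delta$-resonant* if two sectors of $H_B$ have energies within $\delta$ of $\min H_B$. Such degeneracies are rare, by an argument of Wegner's type [13].

**Lemma 3.** *A ball $B$ is $\delta$-resonant with probability at most $C_d|B|^3\delta$.*

*Proof.* Insert the singular value decomposition $M=\sum s_i|a_i\rangle\langle b_i|$ in (11). The interaction contains
$$\sum_{i,j} s_is_j\langle a_i|{\sf n}_x|a_j\rangle\langle b_j|{\sf n}_x|b_i\rangle\le\tfrac12\sum_{i,j} s_is_j\big(|\langle a_i|{\sf n}_x|a_j\rangle|^2+|\langle b_i|{\sf n}_x|b_j\rangle|^2\big).$$
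So the energy of $M$ is at least the mean of the energies of $(MM^\dagger)^{1/2}$ and $(M^\dagger M)^{1/2}$. The sector minima therefore obey $2E(n,n')\ge E(n,n)+E(n',n')$. Thus resonance implies $|E_N-E_{N'}|\le2\delta$ for the minima at two total particle numbers $N\ne N'$.

A common shift of all $\varepsilon_x$ by $s$ changes $E_N-E_{N'}$ by $(N-N')s$. On each diagonal line through the cube of site energies, the event therefore occupies an interval of $s$ of length at most $4\delta$. These lines enter the cube through $|B|$ faces, so the probability is at most $4\delta|B|/W$. Sum over $N,N'$ and use $W\ge1$. ∎

A common shift cannot split two levels of the same sector. Here the attraction supplies a deterministic bound that does not depend on the volume.

Say that $T$ has *complexity* $m\ge\log\Gamma$ if the following hold. Its norm is at most $1$. It is supported in a union $Y$ of disjoint sets of diameter at most $\rho$, where $\rho\ge1$ and $6d\rho|Y|\le m$. It conserves both particle numbers in each of these sets.

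**Lemma 4.** *Suppose that $\hat H=\hat H(S)$ has two eigenvalues at most $\delta$, counted with multiplicity, in a sector $(n,n)$. Then there are unit vectors $M_1,M_2$ with $\langle M_i,\hat HM_i\rangle\le\delta$ and the following property. If $|\langle M_1,TM_2\rangle|\ge\frac12$ for some $T$ of complexity $m$, then $\delta\ge e^{-C_dm^3}$.*

*Proof.* By (11) the two eigenvectors can be chosen Hermitian and orthonormal. If both are semidefinite, take them as $M_1,M_2\ge0$. Otherwise split an indefinite one into its positive and negative parts, $M_+-M_-$. Then
$$\langle M_+,\hat HM_-\rangle=-u\sum_x{\rm Tr}(M_+{\sf n}_xM_-{\sf n}_x)\le0 ,$$
and the eigenvalue equation gives $\langle M_\pm,\hat HM_\pm\rangle\le\delta\|M_\pm\|^2$. Take the normalized $M_\pm$. In both cases $M_1,M_2$ are positive semidefinite and orthogonal. Since $0\le1-e^{-\hat H}\le\hat H$, the Schwarz inequality gives
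$$\langle M_1,e^{-\hat H}M_2\rangle\le\delta .\tag{12}$$

Next we expand $T$ in words made of the letters $n_{x\sigma}$ and $j_{x\sigma}=[\hat H,n_{x\sigma}]$. For neighbors $x,y$,
$$c^\dagger_{x\sigma}c_{y\sigma}=V^{-1}n_{x\sigma}[j_{x\sigma},n_{y\sigma}] .$$
A hop over distance at most $\rho$ is a nested commutator of at most $d\rho$ such hops. Each of the at most $16^{|Y|}$ matrix units in $T$ is, up to sign, a product of at most $2|Y|$ hops and factors $n_{x\sigma}$ or $1-n_{x\sigma}$. So $T$ is a combination of words of length at most $m$, with coefficients of total modulus at most $(C_d\Gamma)^m$.

For a word $O_l\cdots O_1$ and times $0\le\tau_1\le\dots\le\tau_l\le1$, define
$$I(\tau)=\langle M_1,e^{-(1-\tau_l)\hat H}O_l\cdots e^{-(\tau_2-\tau_1)\hat H}O_1e^{-\tau_1\hat H}M_2\rangle .$$
Differentiation in $\tau_i$ replaces $O_i$ by $[\hat H,O_i]$.

Consider first a word in the $n_{x\sigma}$ alone. The Dyson series in $u$ reads
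$$e^{-\hat H}M=\int d\zeta\;\Phi_\zeta M\Phi_\zeta^\dagger .$$
Here $\zeta$ runs over finite subsets of $\Lambda\times[0,1]$, with weight $u\,d\tau$ per point. The matrix $\Phi_\zeta$ is the imaginary-time evolution under $h-\frac12\min H(S)$, with ${\sf n}_x$ inserted at the points of $\zeta$. The function $g(\zeta)={\rm Tr}(M_1\Phi_\zeta M_2\Phi^\dagger_\zeta)$ is nonnegative, and $\int g\,d\zeta\le\delta$ by (12).

Let $\zeta_\uparrow,\zeta_\downarrow$ be the space-time points of the up and down letters. Then
$$|I(\tau)|=\Big|\int d\zeta\,{\rm Tr}(M_1\Phi_{\zeta\cup\zeta_\uparrow}M_2\Phi^\dagger_{\zeta\cup\zeta_\downarrow})\Big|\le\frac12\sum_\sigma\int d\zeta\,g(\zeta\cup\zeta_\sigma).$$
Let $z(\zeta)$ count the points of $\zeta$ on the sites used by the word. Integration over $\tau$ turns the inserted points into points of $\zeta$. It bounds the term $\sigma$ by
$$u^{-|\zeta_\sigma|}\int z^{|\zeta_\sigma|}g\,d\zeta\le m!\,\Gamma^{2m}\int e^{z/\Gamma}g\,d\zeta .$$
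The weight $e^{2z/\Gamma}$ amounts to raising the attraction by $u(e^{2/\Gamma}-1)\le7$ on at most $m$ sites. Hence $\int e^{2z/\Gamma}g\,d\zeta\le e^{7m}$, and the Schwarz inequality yields
$$\int|I(\tau)|\,d\tau\le(m\Gamma)^{C_dm}\delta^{1/2}.\tag{13}$$

For a general word, average $I(\tau)$ against normalized tent functions supported in $(i-1)t\le\tau_i\le it$, where $t\le1/m$. Each letter $j_{x\sigma}$ is a time derivative of a letter $n_{x\sigma}$. After integration by parts, the average is therefore at most $(4/t^2)^m$ times the bound (13). All letters and their commutators with $\hat H$ have norm at most $C_d\Gamma^2$. So the average differs from $I(0)$ by at most $m^2t(C_d\Gamma^2)^m$. Summing over words gives
$$|\langle M_1,e^{-\hat H}TM_2\rangle|\le(m\Gamma)^{C_dm}\big(t+t^{-2m}\delta^{1/2}\big).$$
We may assume $\delta\le1/16$. Then the left side is at least $1/4$, because $\|(1-e^{-\hat H})M_1\|\le\delta^{1/2}$. The choice $t=\frac18(m\Gamma)^{-C_dm}$ gives $\delta^{1/2}\ge t^{2m+1}$. Since $\log\Gamma\le m$, the claim follows. ∎

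We now specify when each site is restored. Put $k_n=\alpha^nk_0$ and $L_n=R_{k_n}$. Given $S_n$, write $j=k_n+1$. Split $S_n$ into *clusters* by joining sites at distance at most $20L_{n+1}$. A cluster $K$ is *regular* if two conditions hold:

- it can be covered by $\nu$ balls of radius $R_j$ centered in $K$;
- no ball $B(x,L_{n+1})$ with $x\in K$ is $\lambda_j$-resonant.

A regular cluster has diameter at most $21\nu L_{n+1}$. Let $S_{n+1}$ be the union of the clusters that are not regular.

**Lemma 5.** *Suppose $H(S_n)$ has a normal form of order $j$, and construct those of orders $i>j$ by Lemma 1. At order $k=k_{n+1}$, the operator $G_K$ of every regular cluster has gap at least $\lambda_k$.*

*Proof.* Fix $K$. Let $G_i$ and $\mathcal U_i$ denote $G_K$ and $\mathcal U$ at order $i$. On the finite torus they converge as $i\to\infty$, and $\hat G_\infty=\mathcal U_\infty^\dagger\hat H(S_n\setminus K)\,\mathcal U_\infty$. By (7), $\pm(G_\infty-G_i)\le\lambda_i^{31}(1+Q)$. By (i), $Q\le2\lambda_i^{-1}(\hat G_i+2\|w_K\|)$. Together these give $\pm(G_\infty-G_i)\le\lambda_i^{29}(1+\hat G_i)$, and so
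$$\tfrac12\hat G_i-2\lambda_i^{29}\le\hat G_\infty\le2\hat G_i+2\lambda_i^{29}.\tag{14}$$
It is thus enough to show that the gap of $H(S_n\setminus K)$ exceeds $3\lambda_k$. Call a unit vector *low* if its expectation of $\hat H(S_n\setminus K)$ is at most $3\lambda_k$. From here on $R=R_j$ and $\lambda=\lambda_j$, so that $3\lambda_k\le\lambda^{40}$.

We first show that low vectors have definite local particle numbers. Split $K$ into *cores* $K_s$ by joining sites at distance at most $20R$. Each core has diameter at most $22\nu R$. Fix a core and a ball $B=B(x,L_{n+1})$ with $x\in K_s$. Let $H'$ be either $H_B$ or $H(S_n\setminus K)$. In both cases, up to a constant,
$$G:=\mathcal U_j^\dagger H'\mathcal U_j=F+v+\mathcal U_j^\dagger w_{K_s}\mathcal U_j+J ,$$
with $J$ supported outside $K_s^{18R}$.

Take the shell $D=K_s^{5R}\setminus K_s^{2R}$. No term reaches across it, so $\mathcal E_DG=G_{\rm in}+G_{\rm out}$. Here $G_{\rm in}$ is supported in $K_s^{2R}$ and is the same for both choices of $H'$, while $G_{\rm out}$ is supported outside $K_s^{5R}$.

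If $\langle\hat G\rangle\le\lambda^{40}$ in some state, then (8) gives $\langle Q_D\rangle\lesssim\lambda^{38}$. The operator $G-\mathcal E_DG$ has norm $\lesssim\lambda^{-1}$ and vanishes between two projectors $P_D$. Hence $\langle\mathcal E_DG\rangle\le\min G+\lambda^{17}$. As $\mathcal E_DG\ge\min G$, we conclude that
$$\min\mathcal E_DG\le\min G+\lambda^{17},\qquad\langle\hat G_{\rm in}\rangle\le\lambda^{17}.\tag{15}$$

Suppose $\hat G_{\rm in}$ had eigenvalues at most $\lambda^2$ in two sectors. Take $H'=H_B$. Complete both eigenvectors by $\Omega$ on $D$ and by one ground state of $G_{\rm out}$, and apply $\mathcal U_j$. By (15) the two resulting vectors have $\langle\hat H_B\rangle\le2\lambda^2$. Since $B$ is not $\lambda$-resonant, both lie within $(2\lambda)^{1/2}$ of a single sector of $B$. But one is mapped to the other by an operator of norm one, supported in $B$, that shifts $(N_\uparrow,N_\downarrow)$ by a fixed nonzero amount. This is impossible.

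Hence $\hat G_{\rm in}\ge\lambda^2(1-\Pi_s)$, where $\Pi_s$ projects on one sector of $K_s^{2R}$. Now take $H'=H(S_n\setminus K)$. By (15), every low $\Psi$ satisfies
$$\|(1-\Pi_s)\,\mathcal U_j^\dagger\Psi\|^2\le\lambda^{15}.\tag{16}$$

Next we connect any two low vectors $\Psi,\Psi'$ by a local operator. By (14) and (9) at order $j$, both $\mathcal U_\infty^\dagger\Psi$ and $\mathcal U_\infty^\dagger\Psi'$ are within $\lambda^{12}$ of unit vectors living in $K^{2R}$. So some $T_0$ of norm one, supported in $K^{2R}$, has $|\langle\Psi,\mathcal U_\infty T_0\,\mathcal U_\infty^\dagger\Psi'\rangle|\ge0.9$. By (7) we can replace $\mathcal U_\infty$ by $\mathcal U_j$, and by (16) we can insert $\Pi=\prod_s\Pi_s$, each at a cost below $\lambda$. Thus
$$|\langle\Psi,T\Psi'\rangle|\ge\tfrac12,\qquad T=\mathcal U_j\Pi T_0\Pi\,\mathcal U_j^\dagger .\tag{17}$$
The operator $\Pi T_0\Pi$ is a sum of products of neutral operators on the sets $K_s^{2R}$. So $T$ is a sum of products of neutral operators on the disjoint sets $K_s^{3R}$. These have diameter at most $23\nu R$ and total volume at most $\nu(9R)^d$. Hence $T$ has complexity $m=(bR)^{d+2}$, however far apart the cores are.

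Finally, suppose the gap of $H(S_n\setminus K)$ is at most $3\lambda_k$. By (17) all low eigenvectors belong to one sector. By spin-flip symmetry that sector has $N_\uparrow=N_\downarrow$. Lemma 4, with (17) applied to $M_1,M_2$, gives $3\lambda_k\ge e^{-C_dm^3}$. But
$$m^3\le b^{9(d+2)k_n}\le(3/2)^k$$
by the choice of $\alpha$. This is a contradiction for large $a$. ∎

Lemmas 5, 2 and 1 close the induction. For every realization of the disorder, $H(S_n)$ has a normal form of each order $k$ with $k_n<k\le k_{n+1}$.

It remains to show that $S_n$ is sparse. We claim that
$$p_n:={\rm Prob}(x\in S_n)\le t_n:=L_{n+1}^{-4d\,2^n}.\tag{18}$$
Since $\log\Gamma\le A\ell$, we have $L_1\le(2A\ell)^{\alpha/\beta}$. For large $A$ and all $\ell\ge2$ this gives $p_0\le2p\le t_0$, and also $L_1^2\le r_0$.

By induction, the event $x\in S_n$ depends only on the energies within $50\nu L_n$ of $x$. Such events are therefore independent for sites more than $R_j=bL_n$ apart. Suppose the cluster of $x$ fails the covering condition. Choosing uncovered sites one after another, each within $21L_{n+1}$ of an earlier one, we find $\nu+1$ sites of $S_n$ in $B(x,21\nu L_{n+1})$ that are pairwise more than $R_j$ apart. This ball has at most $L_{n+1}^{2d}$ sites. Adding the resonance probability from Lemma 3, we get
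$$p_{n+1}\le(L_{n+1}^{2d}\,p_n)^{\nu+1}+C_dL_{n+1}^{5d}\,e^{-aL_n^\beta}.$$
The first term is at most $t_n^{5\alpha/2}\le\frac12t_n^{2\alpha}=\frac12t_{n+1}$. The second is at most $\frac12t_{n+1}$ for large $a$, because $\log(1/t_{n+1})\le8d\alpha^2(\log L_n)^2$. This proves (18).

*Proof of the theorem.* Given $r\ge r_0$, choose $k$ with $10R_k\le r<10R_{k+1}$, and $n$ with $k_n<k\le k_{n+1}$. Then $3r\le L_{n+1}^2$. By (18), the ball $B(x,r)$ meets $S_n$ with probability at most $r^{-d2^n}$. Also $\log r\le\alpha^n\log r_0$ and $\alpha^\beta\le2$, so this probability is at most $\pi(r)$.

If the ball misses $S_n$, then $H+J-H(S_n)$ is supported outside it. Apply (8) to the normal form of order $k$, with $D=B(x,r-2R_k)$. Every ground state $\Psi$ of $H+J$ then obeys $\|(1-P_D)\,\mathcal U^\dagger\Psi\|\le\lambda_k^{18}$. The operator $\mathcal U^\dagger O\mathcal U$ is supported in $D$, and $\mathcal U^\dagger O'\mathcal U$ outside $D$. Let $\omega$ be the state $\mathcal U\Omega$, which has definite particle number. The left side of (3) is at most $4\lambda_k^{18}\|O\|\|O'\|$, and $4\lambda_k^{18}\le e^{-r^\beta}$. ∎

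The theorem also controls the superfluid stiffness. Twist the hopping across one cross-section of the torus by a phase $\theta$, and let $E(\theta)$ be the ground-state energy. By gauge invariance, for almost every $\theta$ the derivative $E'(\theta)$ is the current through the opposite cross-section. Apply (3) with $r=L/4\ge r_0$ to each bond there, taking the twist as $J$. Then $E'$ is within $2VL^{d-1}e^{-r^\beta}$ of a constant. Since $E$ is periodic, the constant obeys the same bound. Hence, with probability at least $1-L^{d-1}\pi(L/4)$,
$$\sup_\theta|E(\theta)-E(0)|\le13\, VL^{d-1}e^{-(L/4)^\beta}.$$
In a superconductor this difference would be of order $L^{d-2}$.

These statements concern a system at finite density. Take $x\notin S_0$ and the initial $q_x$. In a ground state $\langle H-\mathcal E_{\{x\}}H\rangle\le0$. Each $t_e$ with $e\ni x$ changes the parity of site $x$, so
$$\langle q_x\rangle\le\sum_{e\ni x}|\langle t_e\rangle|\le2d\kappa\langle q_x\rangle^{1/2}.$$
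Thus $\langle q_x\rangle\le4d^2\kappa^2$, and the mean filling is $\frac12+\mu/W+O(p)$. At fixed $W>0$ and $u\to\infty$, condition (2) holds and $p\to0$. Every filling in $(0,1)$ is therefore covered. This includes disorder so weak that, for $d\ge3$, the one-particle model has recently been shown to have an interval of absolutely continuous spectrum [14].

We can now compare with the phase diagram of [2]. Let $W_s(U)$ be the supremum of the disorder strengths at which (1) has long-range pair order. For large $|U|/V$, (2) and (4) give
$$W_s(U)\le\frac{V^2}{|U|}\Big(3\log\frac{|U|}{V}\Big)^{A}\longrightarrow0 .\tag{19}$$
The mass-doubling argument of [2,3] predicts $W_s\approx W_c/2$, and was proposed in [2] for strong interaction. By (19) it fails in that limit for the full model. The scale $V^2/|U|$ is that of the pair hopping, so we expect (19) to be sharp apart from the logarithm. We do not prove the matching superconducting phase. Our constants are not optimized and do not locate the transition at $U=-4V$. The proof concerns the Hamiltonian (1) itself, and makes no statement about its frozen-sea truncation.

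To summarize, the localization of pairs by attraction, previously seen on small lattices, holds in the many-body ground state at finite density and for arbitrarily large systems. It occurs at every nonzero disorder strength once the attraction is strong enough. In this phase local observables are insensitive to distant perturbations, pair correlations are short ranged, and the superfluid stiffness vanishes.
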